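\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\L}{\mathrm{L}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\C}{\mathrm{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[The endpoint $\L^3$-criterion in nonsmooth domains]{The Navier--Stokes equations in polyhedral and convex domains: the endpoint $\L^3$-criterion}
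\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a solution to the three-dimensional Navier--Stokes equations with no-slip boundary condition cannot blow up while it stays bounded in $\L^3$, for a class of bounded and exterior Lipschitz domains that contains all Lipschitz polyhedra, all convex domains and their exteriors, and all $\C^1$-domains. This extends the theorem of Escauriaza, Seregin, and \v{S}ver\'ak to boundaries with edges and corners of arbitrary angle. Their proof rests on backward uniqueness for the heat operator, which is false in narrow cones. We replace it by a backward uniqueness theorem that uses the no-slip condition and holds in every Lipschitz cone.
\end{abstract}

\section{Introduction}
\noindent
Let $\Omega \subset \BR^3$ be a bounded or an exterior Lipschitz domain. We are concerned with the regularity of solutions to
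\begin{align}
\label{NS}
\left\{\begin{aligned}
\pd_t u - \Delta u + (u \cdot \nabla) u + \nabla p &= 0 && \text{in } (0,T) \times \Omega, \\
\dv u &= 0 && \text{in } (0,T) \times \Omega, \\
u &= 0 && \text{on } (0,T) \times \pd\Omega, \\
u(0) &= a && \text{in } \Omega.
\end{aligned}\right.
\end{align}
The $\L^p$-theory of the Stokes semigroup for $3/2 - \eps < p < 3 + \eps$ is due to Shen~\cite{Sh} and Tolksdorf~\cite{To} on bounded Lipschitz domains, and to Tolksdorf and Watanabe~\cite{TW} and Watanabe~\cite{Wa} on exterior ones. See~\cite{Sh2} for a recent extension to large $p$. This theory provides for each $a \in \L^3_\sigma(\Omega)$ a maximal mild solution $u \in \C([0,T_*); \L^3_\sigma(\Omega))$, which is global if $a$ is small. It does not say whether $\L^3$ also controls large solutions.

In the whole space this is the theorem of Escauriaza, Seregin, and \v{S}ver\'ak~\cite{ESS}: if $T_* < \infty$, then the $\L^3$-norm is unbounded. It was carried over to the half-space by Seregin~\cite{Se} and to $\C^2$-boundaries by Mikhailov and Shilkin~\cite{MS}. Refinements are in~\cite{BS, AB2}. All these proofs zoom in at a singular point and apply to the vorticity a backward uniqueness theorem for the heat operator in a half-space, with no boundary condition. At an edge or a corner one obtains a cone instead. Backward uniqueness is known in circular cones of aperture larger than $99^\circ$~\cite{LS, WW}, but by an example of Escauriaza, see~\cite{LS}, it \emph{fails} below $90^\circ$. So the known method cannot treat the vertices of a cube, and to our knowledge no endpoint result was available for any domain with an edge.

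The purpose of this paper is to remove this obstruction. An \emph{epigraph} is a set $\{x_3 > \varphi(x')\}$, in some orthonormal coordinates, with $\varphi : \BR^2 \to \BR$ Lipschitz. It is a \emph{Lipschitz cone} if $\varphi$ is positively homogeneous of degree one. A \emph{tangent domain} of $\Omega$ is a nonempty limit of sets $\rho_j^{-1}(\Omega - x_j)$ with $\rho_j \to 0$, in the sense of locally uniform convergence of the boundary graphs. It is either $\BR^3$ or an epigraph.

\begin{defi}
We call $\Omega$ \emph{tame} if for each tangent domain $G \neq \BR^3$ there are $\rho_j \to \infty$ such that $\rho_j^{-1} G$ converges to a Lipschitz cone.
\end{defi}

Suppose that near each boundary point $\Omega$ is $\C^1$-diffeomorphic to the epigraph of a function that is convex, concave, or affine on each of finitely many polyhedral pieces. Then every tangent domain is a linear image of such an epigraph, and for these functions $\varphi(\rho x')/\rho$ converges as $\rho \to \infty$. Hence Lipschitz polyhedra with flat or curved faces, convex domains, exteriors of convex bodies, and $\C^1$-domains are tame. There is no condition on the angles or on the Lipschitz constant. Our main result reads as follows.

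\begin{theo}
\label{Thm: main}
Let $\Omega \subset \BR^3$ be a tame bounded or exterior Lipschitz domain, let $a \in \L^3_\sigma(\Omega)$, and let $u$ be the maximal mild solution to~\eqref{NS}. If $T_* < \infty$, then
\begin{align*}
\limsup_{t \nearrow T_*} \| u(t) \|_{\L^3(\Omega)} = \infty.
\end{align*}
\end{theo}

\begin{corr}
\label{Cor: Leray}
Let $\Omega$ be as above and $T < \infty$. A Leray--Hopf solution $u \in \L^\infty(0,T; \L^3(\Omega))$ belongs to $\C([0,T]; \L^3(\Omega)) \cap \C((0,T]; \L^4(\Omega))$, and it is the only Leray--Hopf solution with its initial value.
\end{corr}

The heart of the paper is the following backward uniqueness theorem. Here $A$ is the Stokes operator, $\BP$ is the Helmholtz projection, and $S(t) := e^{-tA} \BP \dv$.

\begin{theo}
\label{Thm: BU}
Let $K \subset \BR^3$ be a Lipschitz cone. Let $u \in \C((-\infty,0); \L^4(K))$ be real-valued and satisfy
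\begin{gather}
\label{type I}
\sup_{t<0} |t|^{1/8} \| u(t) \|_{\L^4} < \infty, \qquad \lim_{R \to \infty} \sup_{t<0} |t|^{1/8} \| u(t) \|_{\L^4(|x| > R |t|^{1/2})} = 0, \\
\label{ancient}
u(t) = - \int_{-\infty}^t S(t-s) (u \otimes u)(s) \, ds \qquad (t < 0).
\end{gather}
If for $t = 0$ the integral in~\eqref{ancient}, which converges in $\L^2 + \L^4$, is zero, then $u = 0$.
\end{theo}

Theorem~\ref{Thm: main} remains open for Lipschitz domains that are not tame, because the proof of Theorem~\ref{Thm: BU} uses the dilation invariance of $K$. We also do not obtain $\lim$ in place of $\limsup$.

The proof of Theorem~\ref{Thm: BU} uses no Carleman estimate. Since $u$ vanishes at $t = 0$, its Laplace transform solves the Stokes resolvent problem holomorphically across the spectrum. A Rellich-type identity then shows that the pressure has no multipole tail, so that $u$ decays faster than any power of $|x|$. An estimate of all moments, combined with the quadratic nature of the nonlinearity, improves this to Gaussian decay. Finally, we continue $u$ analytically in the radial variable to a sector of opening larger than $\pi/2$. A bounded holomorphic function in such a sector cannot decay like a Gaussian.

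Several tools are borrowed. The reduction to a nearly minimal solution is modelled on Kenig and Koch~\cite{KK}, and the splitting in Lemma~\ref{Lem: smoothing} on Calder\'on~\cite{Ca}. We use the Mellin calculus of Kondrat'ev~\cite{Ko}, the translation method of Savar\'e~\cite{Sa}, and arguments for analyticity in the spirit of Hale and Scheurle~\cite{HS} and Angenent~\cite{An}. Complex dilations were combined with Carlson's theorem by Simon~\cite{Si} to exclude embedded eigenvalues of Schr\"odinger operators.

Section~\ref{Sec: prelim} collects facts on mild solutions, and Section~\ref{Sec: cone} treats the Stokes resolvent problem on cones. Theorem~\ref{Thm: BU} is proved in Section~\ref{Sec: BU}, and Theorem~\ref{Thm: main} and Corollary~\ref{Cor: Leray} in Section~\ref{Sec: main}.

\section{Preliminaries}
\label{Sec: prelim}
\noindent
Functions on an open set $G \subset \BR^3$ are extended by zero. Let $V(G)$ be the closure of $\C^\infty_{c,\sigma}(G)$ in $\H^1$, and put $T(t) := e^{-tA} \BP$. The spectral theorem and Sobolev's inequality give, with constants independent of $G$,
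\begin{align}
\label{S}
t^{1/2} \| S(t) F \|_{\L^2} + t^{7/8} \| S(t) F \|_{\L^4} + t^{9/10} \| S(t) F \|_{\dot{\H}^{4/5}(\BR^3)} + t \| \nabla S(t) F \|_{\L^2} \leq C \| F \|_{\L^2}.
\end{align}
The same holds for complex $t$ in any sector $|\arg t| \leq \pi/2 - \eps$. For the Bogovski\u{\i} operator and the Ne\v{c}as inequality $\inf_c \| p - c \|_{\L^2} \leq C \| \nabla p \|_{\H^{-1}}$ on bounded Lipschitz domains we refer to~\cite{Ga}.

\subsection{The Stokes semigroup on tangent domains}
By a diagonal argument, nonempty limits of translates and dilates of tangent domains are tangent domains. Let $G_j \to G$, where the $G_j$ are tangent domains or blow-ups of $\Omega$. Each field in $\C^\infty_{c,\sigma}(G)$ lies in $V(G_j)$ for large $j$. Conversely, a weak limit of elements of $V(G_j)$ is solenoidal and vanishes outside $G$. It thus lies in $V(G)$: translate it into $G$, cut it off at infinity with Bogovski\u{\i}'s operator, and mollify. So the Stokes forms converge in the sense of Mosco~\cite{Mo}, and
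\begin{align}
\label{Mosco}
T_j(t) f \to T(t) f \quad \text{in } \H^1(\BR^3) \qquad (t > 0, \ f \in \L^2(\BR^3)).
\end{align}

\begin{prop}
\label{Prop: Lp}
There are $\eps, C > 0$ such that on $\Omega$ and on each of its tangent domains
\begin{align*}
\| T(t) f \|_{\L^p} \leq C \| f \|_{\L^p} \quad (3/2 - \eps \leq p \leq 3 + \eps), \qquad \| T(t) f \|_{\L^4} \leq C t^{-1/8} \| f \|_{\L^3}.
\end{align*}
\end{prop}

\begin{proof}
On $\Omega$, the Helmholtz projection and the semigroup are bounded in this range~\cite{FMM, Sh, TW}, and $\| \nabla T(t) f \|_{\L^3} \leq C t^{-1/2} \| f \|_{\L^3}$ by~\cite{To, Wa}. The Gagliardo--Nirenberg inequality gives the second estimate. Both estimates are scale invariant and pass to limits by~\eqref{Mosco}.
\end{proof}

\subsection{Mild solutions}
A \emph{solution} on an interval $I$ is a real field $u \in \C(I; \L^4) \cap \L^\infty(I; \L^3)$ with
\begin{align}
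\label{mild}
u(t) = T(t-s) u(s) - \int_s^t S(t - \tau) (u \otimes u)(\tau) \, d\tau \qquad (s < t).
\end{align}
By~\eqref{S}, a solution is determined by its value at any earlier time. Kato's iteration~\cite{Ka} with Proposition~\ref{Prop: Lp} shows that the mild solution with datum $a \in \L^3_\sigma(\Omega)$ is a solution in this sense on compact subintervals of $(0,T_*)$. If $T_* < \infty$, then $\| u(t) \|_{\L^4}$ is unbounded near $T_*$. Otherwise the integral in~\eqref{mild} would converge in $\L^2 \cap \L^4$ as $t \to T_*$, and $u$ could be continued.

\begin{lemm}
\label{Lem: smoothing}
There is $\eps_0 > 0$ with the following property. If $u$ is a solution on $[t_0, 0]$ and $u(t_0) = a + b$ with $\| a \|_{\L^3} + |t_0|^{-1/4} \| b \|_{\L^2} \leq 2 \eps_0$, then $\| u(t) \|_{\L^4} \leq C |t_0|^{-1/8}$ for $t_0/2 \leq t \leq 0$.
\end{lemm}

\begin{proof}
Let $t_0 = -1$ and $l(t) := T(t+1) a$. Then $w := u - l$ is in the energy class, and
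\begin{align*}
\tfrac12 \tfrac{d}{dt} \| w \|_{\L^2}^2 + \| \nabla w \|_{\L^2}^2 \leq \big( \| l \|_{\L^4}^2 + C \| l \|_{\L^3} \| \nabla w \|_{\L^2} \big) \| \nabla w \|_{\L^2}.
\end{align*}
For small $\eps_0$ we find $t_1 \in (-3/4, -1/2)$ with $\| w(t_1) \|_{\H^1} \leq C \eps_0$. Thus $\| T(t - t_1) u(t_1) \|_{\L^4} \leq C \eps_0$ for $t \geq t_1$. Conclude by~\eqref{mild}, \eqref{S}, and a continuity argument.
\end{proof}

\begin{lemm}
\label{Lem: compact}
Let $G_j \to G$, and let $u_j$ be solutions on $G_j$ on intervals $[-L_j, 0]$ with $L_j \to \infty$. Suppose that they are uniformly bounded in $\L^3 \cap \L^4$.
\begin{enumerate}
\item A subsequence converges in $\C_{\mathrm{loc}}((-\infty,0]; \L^4_{\mathrm{loc}}(\BR^3))$ to a solution on $G$.
\item For each $\eps > 0$ there is $c > 0$ such that for large $j$ and every measurable set $E$ with $\| u_j(0) \|_{\L^4(E)} \geq \eps$ there is a unit ball $B$ meeting $E$ with $\| u_j(0) \|_{\L^4(B)} \geq c$. This does not require the $G_j$ to converge.
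\end{enumerate}
\end{lemm}

\begin{proof}
Start~\eqref{mild} a long time $L$ earlier and write $u_j = l_j + w_j$. The linear term satisfies $\| l_j \|_{\L^4} \leq C L^{-1/8}$. For fixed $L$, the Duhamel term $w_j$ is bounded and equicontinuous in time with values in $\H^{4/5}(\BR^3)$, which embeds compactly into $\L^4_{\mathrm{loc}}$. This gives the convergence. To pass to the limit in~\eqref{mild}, test with $\phi \in \C_c^\infty(\BR^3)$ and use~\eqref{Mosco}. Note that $T_j(t) \phi$ also converges in $\L^{3/2}$, by interpolation.

For (2) put $g := \min(|u_j(0)|, 2 |w_j(0)|)$, so that $|u_j(0)| \leq g + 2 |l_j(0)|$. Summing over small cubes $Q$ of a fixed grid that meet $E$, we get
\begin{align*}
\| g \|_{\L^4(E)}^4 \leq C \sup_Q \| u_j(0) \|_{\L^4(Q)}^2 \, \| w_j(0) \|_{\H^{4/5}}^2.
\end{align*}
Choose $L$ with $\| l_j(0) \|_{\L^4} \leq \eps/4$.
\end{proof}

\subsection{Crossing the real axis}
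We use the following form of the maximum principle. If $f$ is holomorphic near $|\lambda - \lambda_0| \leq \varrho$, where $\lambda_0 \in \BR$, and $|f(\lambda)| \leq B / |\Im \lambda|$ there, then
\begin{align}
\label{cross}
|f(\lambda)| \leq C B / \varrho \qquad (|\lambda - \lambda_0| \leq \varrho / 2).
\end{align}
To see this, multiply $f$ by $(\lambda - \lambda_0)^2 - \varrho^2$. By duality, \eqref{cross} applies to the norms of vector-valued functions.

\section{Properties of the Stokes resolvent problem on Lipschitz cones}
\label{Sec: cone}
\noindent
Let $K = \{ x_3 > \varphi(x') \}$ be a Lipschitz cone, and let $\Gamma := \{ y_3 > \mathrm{Lip}(\varphi) |y'| \}$. Then $\overline{K} + \Gamma \subset K$. We write $r = |x|$, $K_{a,b} := K \cap \{ a < r < b \}$, $f^y := f(\cdot - y)$, and
\begin{align*}
\| f \|_k := \| r^k f \|_{\L^2(K)}, \qquad [f]_R := \| f \|_{\L^2(K_{R,2R})} \quad (R \geq 1).
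\end{align*}
In local estimates, the annuli on the right-hand side are tacitly enlarged by a fixed factor.

Let $\Sigma := K \cap \mathbb{S}^2$ and $\nu := (1/4 - \Delta_\Sigma)^{1/2}$, where $\Delta_\Sigma$ is the Neumann Laplacian. Its eigenvalues are $1/2 = \nu_1 < \nu_2 < \dots$, and $O(k^2)$ of them lie below $k$. We have $\Delta (r^{z - 1/2} \phi) = r^{z - 5/2} (z^2 - \nu^2) \phi$. A \emph{multipole of index $\nu_j$} is a function $h = r^{-\nu_j - 1/2} \phi$ with $\nu \phi = \nu_j \phi$. It is harmonic, satisfies the Neumann condition, and $[\nabla h]_R = c R^{-\nu_j}$. The Mellin transform $\hat{f}(z) := \int_0^\infty r^{z - 1/2} f(r \, \cdot) \, dr$ satisfies
\begin{align*}
2 \pi \| f \|_{k-1}^2 = \int_\BR \| \hat{f}(k + i \xi) \|_{\L^2(\Sigma)}^2 \, d\xi.
\end{align*}
For $E \subset \BR$ let $\Pi_E$ be the projection onto the frequencies $\xi \in E$ on this line.

Throughout this section $1/4 \leq |\lambda| \leq 4$, $F \in \L^2$, and $v \in V(K)$ solves
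\begin{align}
\label{res}
- \Delta v - \lambda v + \nabla p = \dv F \quad \text{in } K.
\end{align}
Put $\CU := \| v \|_{\H^1} + \| F \|_{\L^2}$. By the Ne\v{c}as inequality on dyadic annuli we may normalize $p$ such that $\| p / (1 + r) \|_{\L^2} \leq C \CU$. If $v$, $\nabla v$, and $F$ decay faster than any power, then so does $p$. Testing with $\omega^2 \bar{v}$ for a real weight $\omega$ gives
\begin{align}
\label{energy}
\| \omega v \|_{\L^2} + \| \omega \nabla v \|_{\L^2} \leq \frac{C}{\dist(\lambda, [0,\infty))} \Big( \| \omega F \|_{\L^2} + \big\| (|v| + |p|) \nabla \omega \big\|_{\L^2} \Big).
\end{align}
An additional right-hand side $f$ in~\eqref{res} adds $\| \omega f \|_{\L^2}$ to the bracket.

\subsection{A pressure estimate}
For $k \geq 0$ put $\bar{k} := k + 1$ and
\begin{align*}
B_k(\psi) := \| \nabla \psi \|_{-k} + \bar{k} \| \psi \|_{-k-1} + \bar{k}^{-1} \| \Delta \psi \|_{1-k}.
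\end{align*}

\begin{lemm}
\label{Lem: shift}
Let $\psi$ satisfy the homogeneous Neumann condition in the weak sense, let $\Psi$ be the zero extension of $\nabla \psi$, and let $y \in \Gamma$ with $|y| \leq 1$. Then
\begin{align*}
\| 1_{r \geq 4 \bar{k}} (\Psi - \Psi^y) \|_{1/2 - k} \leq C \bar{k}^{1/2} B_k(\psi).
\end{align*}
If $\psi$ is homogeneous and harmonic, then $[\Psi - \Psi^y]_R \leq C R^{-1/2} [\Psi]_R$ for $R \geq 4$.
\end{lemm}

\begin{proof}
If $\psi$ has bounded support, then testing the Neumann problem with $\psi(\cdot + y) - \psi$ gives
\begin{align*}
\| \Psi - \Psi^y \|_{\L^2}^2 = 2 \Re \int_K (\psi(\cdot + y) - \psi) \Delta \bar{\psi} \leq 2 |y| \, \| \nabla \psi \|_{\L^2} \| \Delta \psi \|_{\L^2}.
\end{align*}
Radial cut-offs preserve the Neumann condition, because $K$ is a cone. For the first claim, apply this inequality to the pieces of a radial partition of unity whose shells have thickness $r / \bar{k}$. On each shell the weight is comparable to a constant. For the second claim use one dyadic cut-off.
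\end{proof}

\begin{lemm}
\label{Lem: pressure}
\begin{enumerate}
\item Let $k > 0$ differ from all $\nu_j$, and suppose that
\begin{align*}
D := \CU + \big\| 1_{r \geq 1} (|\nabla v| + |F|) \big\|_{k - 1/2} + \| 1_{r \geq 1} v \|_{k-1} < \infty.
\end{align*}
Then there is a sum $h$ of multipoles of indices less than $k$, with coefficients bounded by $C_k D$, such that $[p - h]_R \leq C_k D R^{1-k}$. If $v$ and $F$ depend holomorphically on $\lambda$, then so does $h$.
\item Suppose that $v$, $\nabla v$, and $F$ decay faster than any power. Let $k \geq 2$, $E \subset \BR$, and $d := \dist(k + i E, \{ \nu_j \}) > 0$. Then, with $C$ independent of $k$ and $E$,
\begin{align*}
k \| \Pi_E p \|_{k-1} \leq C \Big( 1 + \frac{k}{d} \Big) \Big( k^{1/2} \big\| |\nabla v| + |F| \big\|_{k - 1/2} + k \big\| |v| + |\nabla v| + |F| \big\|_{k-1} + (C k)^k \CU \Big).
\end{align*}
\end{enumerate}
\end{lemm}

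\begin{proof}
Fix $\eta_0 \in \C_c^\infty(\Gamma \cap B_{1/2}(0))$ with integral one. Put $\eta := 2 \eta_0 - \eta_0 * \eta_0$ and $\tilde{p}(x) := \int p(x + y) \eta(y) \, dy$. By the Ne\v{c}as inequality on patches of unit size, $p - \tilde{p}$ is locally bounded in $\L^2$ by $|v| + |\nabla v| + |F|$. It thus suffices to estimate $\tilde{p}$.

Let $\psi$ solve the Neumann problem $\Delta \psi = f$. Then $\dv \Psi = f$ in $\BR^3$, and $\Psi * \eta$ is a smooth field supported in $K$. Test~\eqref{res} with this field. Since $\int v \cdot \Psi = 0$ and $\delta - \eta = (\delta - \eta_0) * (\delta - \eta_0)$, we obtain
\begin{align}
\label{duality}
\int \tilde{p} f = \CI(\psi) := \int (\nabla v + F) : \nabla (\Psi * \eta) + \lambda \int (v - v * \check{\eta}_0) \cdot (\Psi - \Psi * \eta_0),
\end{align}
where $\check{\eta}_0(y) = \eta_0(-y)$. This is justified by cutting off at infinity, either if $B_0(\psi) < \infty$, or if $B_k(\psi) < \infty$ and all data decay faster than any power. Both $\nabla (\Psi * \eta)$ and $\Psi - \Psi * \eta_0$ are averages of differences $\Psi - \Psi^y$, and $v - v * \check{\eta}_0$ is locally bounded by $\nabla v$. Use Lemma~\ref{Lem: shift} for $r \geq 4 \bar{k}$, and the bound $(C \bar{k})^k B_k(\psi)$ for the $\L^2$-norm of $\Psi$ on the remaining region. This gives
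\begin{align}
\label{I bound}
|\CI(\psi)| \leq C B_k(\psi) \Big( \bar{k}^{1/2} \big\| 1_{r \geq 1} (|\nabla v| + |F|) \big\|_{k - 1/2} + (C \bar{k})^k \CU \Big).
\end{align}
Let $\| f \|_{1-k} = 1$, and let $f$ be a superposition of functions $r^{z - 5/2} \phi$ with $z \in k + i E$. Invert $z^2 - \nu^2 = (z - \nu)(z + \nu)$ and use that $\nu$ is self-adjoint. This yields a solution $\psi_k$ with $B_k(\psi_k) \leq C (d^{-1} + \bar{k}^{-1})$. Now (2) follows from~\eqref{duality} and~\eqref{I bound} by duality.

For (1) take $E = \BR$ and $f \in \C_c^\infty(K)$, and use~\eqref{duality} with $\psi_0$. By the residue theorem, $\psi_0 - \psi_k$ is a finite sum of terms $c(f) r^{\nu_j - 1/2} \phi$ with $\nu_j < k$, where $c(f)$ is the integral of $f$ against a multipole of index $\nu_j$. By Lemma~\ref{Lem: shift}, $|\CI(r^{\nu_j - 1/2} \phi)| \leq C_k D$. These numbers are the coefficients of $h$, and~\eqref{I bound} shows that $\| \tilde{p} - h \|_{k-1} \leq C_k D$.
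\end{proof}

\begin{corr}
\label{Cor: small weights}
Let $0 \leq k < 1/2$, $N > 0$, and $\omega := \min(r, N)^k$. Then
\begin{align*}
\| \omega S(t) F \|_{\L^4} \leq C_k t^{-7/8} \| (\omega + t^{k/2}) F \|_{\L^2}.
\end{align*}
Moreover, $F \mapsto S(t) (1_{r < R} F)$ is compact from $\L^2$ to $\L^4$.
\end{corr}

\begin{proof}
Let $|\lambda| = 1$ stay away from $[0,\infty)$, so that $\CU \leq C \| F \|_0$. There are no multipoles of index below $1/2$. So Lemma~\ref{Lem: pressure}(1) with an exponent in $(k, 1/2)$, together with~\eqref{energy} on dyadic annuli, gives
\begin{align}
\label{weighted res}
\| v \|_k + \| \nabla v \|_k \leq C (\| F \|_k + \| F \|_0).
\end{align}
Scaling, Sobolev's inequality, and the Cauchy integral for the semigroup give the claim for $\omega = r^k$. For finite $N$, apply this to $1_{r < N} F$ and apply~\eqref{S} to $1_{r \geq N} F$. By~\eqref{weighted res} and Rellich's theorem, $F \mapsto (1 + A)^{-1} \BP \dv (1_{r < R} F)$ is compact in $\L^2$. Compose it with $(1 + A) T(t)$.
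\end{proof}

\subsection{A Rellich-type lemma}
Away from the spectrum, a multipole together with a boundary layer is an admissible far field. On the spectrum it is not.

\begin{lemm}
\label{Lem: Rellich}
Let $\lambda > 0$, and let $h$ be a finite sum of multipoles whose term $h_*$ of smallest index $\nu_*$ is nonzero. Put $\ell := R^{-\nu_* - 1/2}$. Then it is impossible that, as $R \to \infty$,
\begin{align*}
[\nabla v]_R + [v - \lambda^{-1} \nabla h]_R = O(\ell) \qquad \text{and} \qquad [F]_R + R^{-1} [p - h]_R = o(\ell).
\end{align*}
\end{lemm}

\begin{proof}
Suppose the contrary. Put $H := \lambda^{-1} \nabla h$ and $w := v - H$, so that $[H]_R = O(R^{1/2} \ell)$. Let $y := \eps e_3$ with $0 < \eps \leq 1$, and let $\chi := \chi_0(r/R)$, where $\chi_0$ is smooth, positive on $(1,2)$, and zero elsewhere. Define $\mathsf{b}(f,g) := \Re \int \chi f \cdot \overline{(g - g^y)}$. Then
\begin{align}
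\label{b}
2 \mathsf{b}(f,f) = \int \chi |f - f^y|^2 + \int (\chi - \chi^{-y}) |f|^2.
\end{align}
The field $v - v^y$ lies in $V(K)$, and $[v - v^y]_R \leq C \eps \ell$. Test the equation $- \Delta v - \lambda w + \nabla (p - h) = \dv F$ with $\chi \overline{(v - v^y)}$. This gives $\mathsf{b}(\nabla v, \nabla v) - \lambda \mathsf{b}(w,v) = o(\ell^2)$. By~\eqref{b} we have $\mathsf{b}(\nabla v, \nabla v) \geq - C \ell^2 / R$, so $\mathsf{b}(w,v) \geq - o(\ell^2)$.

Next, $\mathsf{b}(w,v) = \mathsf{b}(v,v) - \mathsf{b}(H,H) - \mathsf{b}(H,w)$. The zero extension of $w$ is solenoidal away from the origin, and hence
\begin{align*}
\lambda \mathsf{b}(H,w) = - \Re \int_K \big( h \nabla \chi - (h \nabla \chi)(\cdot + y) \big) \cdot \bar{w} = O(R^{-1/2} \ell^2).
\end{align*}
Similarly $\int (\chi - \chi^{-y}) (|v|^2 - |H|^2) = O(R^{-1/2} \ell^2)$. So~\eqref{b} yields
\begin{align*}
\int \chi |H - H^y|^2 \leq \int \chi |v - v^y|^2 + o(\ell^2) \leq C \eps^2 \ell^2 + o(\ell^2).
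\end{align*}
By Lemma~\ref{Lem: shift} we may replace $h$ by $h_*$ here. Rescale to $R = 1$, and keep only the strip $Z_\delta := \{ 0 < x_3 - \varphi(x') < \delta \}$ with $\delta = \eps / R$, on which the translate vanishes. We obtain
\begin{align*}
\limsup_{\delta \to 0} \frac{1}{\delta} \int_{Z_\delta} \chi_0 |\nabla h_*|^2 \leq C \eps.
\end{align*}
Since $\eps$ is arbitrary, the limit is zero. Multiplying $\nabla h_*$ by $\min(1, (x_3 - \varphi)/\delta)$ and letting $\delta \to 0$ shows that its zero extension is curl-free in the shell $1 < r < 2$. It is also solenoidal there, hence real analytic, hence zero. This is a contradiction.
\end{proof}

\subsection{Estimates of high moments}
Suppose now that $\beta \mapsto (v, e^\beta p, e^\beta F)(e^\beta \cdot)$ extends holomorphically to a neighborhood of $|\Im \beta| \leq \theta_0$. Its value $(v_\theta, p_\theta, F_\theta)$ at $\beta = i \theta$ solves~\eqref{res} with $e^{2 i \theta} \lambda$ in place of $\lambda$. Assume that these numbers stay away from $[0,\infty)$, that $\CU \leq C$ for all $\theta$, and that all the moments
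\begin{align*}
m_k := \max_{|\theta| \leq \theta_0} \big( \| v_\theta \|_k + \| \nabla v_\theta \|_k + k \| p_\theta \|_{k-1} \big), \qquad f_k := \max_{|\theta| \leq \theta_0} \| F_\theta \|_k
\end{align*}
are finite. By Weyl's law, each interval $[n, n+1]$ with $n \geq 2$ contains a number $k$ with $\dist(k, \{ \nu_j \}) \geq c k^{-2}$. We call such $k$ \emph{good}.

\begin{prop}
\label{Prop: moments}
\begin{enumerate}
\item For good $k$ we have $m_k \leq k^C f_k + k^{Ck}$.
\item For each $\alpha \geq 0$ there are $b_0$ and $k_0$ with the following property. Let $b \geq b_0$, $N \geq 1$, and $W(k) := (b k (1 + k/N)^\alpha)^k$. If $f_k \leq C_1 W(k)$ for $k \geq 2$ and $\sup_{k \geq 2} m_k / W(k) < \infty$, then
\begin{align*}
m_k \leq C \Big( 1 + C_1 + \sup_{2 \leq l \leq k_0} m_l \Big) W(k) \qquad (k \geq 2),
\end{align*}
where $C$ does not depend on $b$ and $N$.
\end{enumerate}
\end{prop}

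\begin{proof}
(1) Combine~\eqref{energy} for $\omega = r^k$ with Lemma~\ref{Lem: pressure}(2) for $E = \BR$. The lower moments are absorbed by the inequality $k^C \| f \|_{k-j} \leq \frac{1}{8} \| f \|_k + k^{C'k} \| f \|_0$ for $j = 1/2$ and $j = 1$.

(2) Put $M := \sup_{k \geq 2} m_k / W(k)$. We first show that the frequencies close to the resonances are negligible. Dilation by $e^{i\theta}$ multiplies $\| \hat{p}(k + i \xi) \|$ by $e^{\theta \xi}$. Hence
\begin{align*}
\int_\BR \| \hat{p}(k + i \xi) \|^2 e^{2 \theta_0 |\xi|} \, d\xi \leq C M^2 W(k)^2.
\end{align*}
The function $\log \| \hat{p} \|$ is subharmonic. Average it over the disc of radius $\varrho k$ centered at a point $k + i \xi$ and apply Jensen's inequality. The mean of $|\Im z|$ over the disc is at least $c \varrho k$. Since $0 \leq (\log W)'' \leq (1 + 2 \alpha)/k$, the mean of $\log W(\Re z)$ is at most $\log W(k) + C_\alpha \varrho^2 k$. Thus, for large $k$,
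\begin{align*}
\| \hat{p}(k + i \xi) \| \leq C M W(k) \exp \big( C_\alpha \varrho^2 k - c \theta_0 \varrho k \big).
\end{align*}
Choose first $\varrho$ and then $\eps$ small, depending only on $\alpha$ and $\theta_0$. For $E := [-\eps k, \eps k]$ we obtain, with a new $c > 0$,
\begin{align*}
k \| \Pi_E p_\theta \|_{k-1} \leq C k^2 e^{-ck} M W(k).
\end{align*}
On the complement of $E$ apply Lemma~\ref{Lem: pressure}(2) with $d \geq \eps k$. Insert both bounds into~\eqref{energy}, and note that $W(k - j) \leq (bk)^{-j} W(k)$. For large $b$ and $k$ this gives
\begin{align*}
m_k \leq C \big( 1 + C_1 + b^{-1/2} M + k^2 e^{-ck} M \big) W(k).
\end{align*}
For $b \geq b_0$ and $k \geq k_0$ the terms with $M$ are absorbed.
\end{proof}

\section{Backward uniqueness in Lipschitz cones}
\label{Sec: BU}
\noindent
We prove Theorem~\ref{Thm: BU} in five steps. Constants may depend on $K$ and $u$. All bounds are scale invariant, so they hold uniformly for the rescalings $\rho u(\rho x, \rho^2 t)$, which satisfy the same hypotheses. Put $Y := r / |t|^{1/2}$ and
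\begin{align*}
\mu_k := \sup_{t<0} |t|^{1/8} \| Y^k u(t) \|_{\L^4}, \qquad a_k := \max(1, \mu_k^{1/k}).
\end{align*}

\subsection*{Step 1: A first decay rate and analyticity}
We claim that $\mu_k < \infty$ for $k < 1/4$. Let $\mu_k^N$ be defined with $\min(Y,N)$ in place of $Y$. Apply Corollary~\ref{Cor: small weights} to~\eqref{ancient}, and split $u \otimes u$ at $Y = R$. The time integrals converge because $k < 1/4$. By~\eqref{type I} we get $\mu_k^N \leq \eps_R \mu_k^N + C_R$ with $\eps_R \to 0$ as $R \to \infty$. Absorb the first term and let $N \to \infty$.

Let $X$ be the space of $z \in \C((-\infty,0); \L^4)$ with $\| z \|_X := \sup |t|^{1/8} \| z(t) \|_{\L^4} < \infty$. For $g = (g_1, g_2) \in \BR^2$ put $(g z)(x,t) := z(e^{g_1} x, e^{g_2} t)$.

\begin{lemm}
\label{Lem: analytic}
The map $g \mapsto g u \in X$ extends holomorphically to a neighborhood of $0 \in \mathbb{C}^2$. On this neighborhood $\| \nabla (g u)(t) \|_{\L^2} \leq C |t|^{-1/4}$.
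\end{lemm}

\begin{proof}
Since $K$ is a cone, $g u = \CN_g(g u, g u)$, where
\begin{align*}
\CN_g(z,z')(t) := - e^{g_2 - g_1} \int_{-\infty}^t S \big( e^{g_2 - 2 g_1} (t - s) \big) (z \otimes z')(s) \, ds.
\end{align*}
By~\eqref{S}, this is a bounded bilinear map on $X$ that is holomorphic in $g$ near $0$.

Let $\| z \|_X \leq 1$, and let $y$ be $\CN_0(u,z)$ or $\CN_0(z,u)$. Then $\| g y - y \|_X \to 0$ as $g \to 0$ in $\BR^2$, uniformly in $z$. Indeed, by scaling it suffices to consider $t = -1$. There $y$ is uniformly H\"older continuous in time with values in $\L^4$. Up to an arbitrarily small error, \eqref{type I} allows us to restrict the integral to $-L < s < -1 - 1/L$ and the integrand to $r < R$. So by Corollary~\ref{Cor: small weights} the values $y(-1)$ lie in a fixed compact subset of $\L^4$, on which dilations are uniformly continuous.

Let $P z$ be the average of $g z$ against a Gaussian on $\BR^2$ of small variance. Then $\| P \| \leq C$, and $g \mapsto g P u$ is entire. By the above, the operators $(1 - P) \CN_0(u, \cdot)$ and $(1 - P) \CN_0(\cdot, u)$, and the element $(1 - P) u$, are as small as we wish. For small complex $g$ the map
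\begin{align*}
y \mapsto (1 - P) \CN_g(g P u + y, g P u + y)
\end{align*}
is therefore a contraction on a small ball of $X$. Its fixed point is holomorphic in $g$, and it equals $g (1 - P) u$ for real $g$. This proves the first claim. In particular $g u \otimes g u$ is locally Lipschitz in time with values in $\L^2$. Freezing it near $s = t$ in the integral and using~\eqref{S} gives the gradient bound.
\end{proof}

Thus $u(\zeta x, t)$ is holomorphic in $\zeta$ and $-t$ in thin sectors around the positive axis. Let the neighborhood contain $\{ |g| \leq \delta_0 \}$, where $\delta_0 \leq 0.009$, and let $\mu_l < \infty$. For real $g$ in this ball,
\begin{align*}
|t|^{1/8} \| (g u)(t) \|_{\L^4(Y > R)} \leq C \min(1, (1.02 \, a_l / R)^l).
\end{align*}
By the two-constants theorem, there is $\delta_1 \in (0, 10^{-3})$, independent of $l$, such that the same bound holds with exponent $0.98 \, l$ for imaginary $g$ with $|g| \leq 2 \delta_1$. Integrating in $R$, we find for these $g$
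\begin{align}
\label{quadratic}
\| (g u \otimes g u)(t) \|_k = \| r^{k/2} (g u)(t) \|_{\L^4}^2 \leq C (1.02 \, a_{k/1.9})^k |t|^{k/2 - 1/4}.
\end{align}
The gain from $k$ to $k / 1.9$ will drive the argument.

\subsection*{Step 2: The Laplace transform}
For $\lambda = \gamma + i \tau$ with $\gamma > 0$ put
\begin{align*}
v(\lambda) := \int_{-\infty}^0 e^{\lambda t} u(t) \, dt, \qquad F(\lambda) := - \int_{-\infty}^0 e^{\lambda t} (u \otimes u)(t) \, dt.
\end{align*}
These functions are holomorphic with values in $\L^4$ and $\L^2$, respectively. Let $\tau \neq 0$. Insert~\eqref{ancient} and use
\begin{align*}
\int_s^0 e^{\lambda t} e^{-(t-s)A} \, dt = (A - \lambda)^{-1} (e^{\lambda s} - e^{sA}).
\end{align*}
The contribution of $e^{sA}$ vanishes by the hypothesis at $t = 0$. Hence $v = (A - \lambda)^{-1} \BP \dv F$, that is, \eqref{res} holds. By~\eqref{cross}, $v$ is holomorphic with values in $V(K)$ also across the positive axis, and~\eqref{res} persists there.

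By Step 1 we may dilate by $e^{i \theta}$ with $|\theta| \leq \delta_1$, and we may rotate the path of integration by $\pm \delta_1$. With $\tilde{\gamma} := \gamma \cos \delta_1 + |\tau| \sin \delta_1$, estimate~\eqref{quadratic} gives
\begin{align}
\label{F}
\| F_\theta(\lambda) \|_k \leq C (1.02 \, a_{k/1.9})^k \, \Gamma(k/2 + 3/4) \, \tilde{\gamma}^{-k/2 - 3/4},
\end{align}
where $\Gamma(\cdot)$ denotes Euler's function. Likewise $\| F_\theta(\lambda) \|_0 \leq C |\lambda|^{-3/4}$. In particular $\CU \leq C$ for $1/4 \leq |\lambda| \leq 4$. We recover $u$ by
\begin{align}
\label{inversion}
u(t) = \frac{1}{2 \pi} \int_\BR e^{-\lambda t} v(\lambda) \, d\tau.
\end{align}

\subsection*{Step 3: Decay faster than any power}
Say that $f(\lambda)$ has \emph{order $\kappa$} if $[f(\lambda)]_R \leq C_k R^{-k}$ for each $k < \kappa$. This is required uniformly for $1/4 \leq |\lambda| \leq 4$, $\Re \lambda > 0$, and all rescalings of $u$.

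\begin{lemm}
\label{Lem: order}
If $F$ has order $\kappa_F > 0$, then $\nabla v$ has order $\kappa_F$ and $v$ has order $\kappa_F - 1/2$.
\end{lemm}

\begin{proof}
Suppose that $\nabla v$ has order $\kappa < \kappa_F$ and $v$ has order $\kappa - 1/2$. This holds for $\kappa = 0$. Let $\kappa < k < \min(\kappa + 1/2, \kappa_F)$ with $k \notin \{ \nu_j \}$. It suffices to show the same statement with $k$ in place of $\kappa$.

Lemma~\ref{Lem: pressure}(1) provides a holomorphic sum $h(\lambda)$ of multipoles with $[p - h]_R \leq C R^{1-k}$. Let $\nu_*$ be the smallest index whose term does not vanish identically in $\lambda$, with $\nu_* = \infty$ if $h \equiv 0$. For large $r$ the field $\phi := (1_K \nabla h) * \eta_0$ is smooth, solenoidal, and supported in $K$. By Lemma~\ref{Lem: shift},
\begin{align*}
[\phi - \nabla h]_R + [\nabla \phi]_R \leq C R^{-\nu_* - 1/2}.
\end{align*}
The field $w := v - \phi / \lambda$ vanishes on $\pd K$ and solves
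\begin{align*}
- \Delta w - \lambda w + \nabla (p - h) = \dv (F + \nabla \phi / \lambda) + \phi - \nabla h.
\end{align*}
Apply~\eqref{energy} with a dyadic cut-off, and note that $R^{-1} [w]_R \leq C (R^{-k} + R^{-\nu_* - 1})$. We get a bound for $[w]_R + [\nabla w]_R$ with the factor $1 / |\Im \lambda|$, which is removed by~\eqref{cross} and rescaling. Thus for large $R$ and all $\lambda$ under consideration, including real ones,
\begin{align*}
[\nabla v]_R + [v - \lambda^{-1} \nabla h]_R \leq C (R^{-k} + R^{-\nu_* - 1/2}).
\end{align*}
If $\nu_* + 1/2 < k$, pick a real $\lambda$ at which the term of index $\nu_*$ is nonzero. This contradicts Lemma~\ref{Lem: Rellich}. Hence $\nu_* \geq k - 1/2$, and the claim follows.
\end{proof}

Let $\kappa \geq 1/4$ and suppose that $\mu_k < \infty$ for all $k < \kappa$. By~\eqref{F}, $F$ has order $1.9 \kappa$. Lemma~\ref{Lem: order}, the inequality $\| f \|_{\L^4} \leq C \| f \|_{\L^2}^{1/4} \| \nabla f \|_{\L^2}^{3/4}$, and scaling give
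\begin{align*}
\| r^k v(\lambda) \|_{\L^4} \leq C_k |\lambda|^{-k/2 - 7/8} \qquad (0 \leq k < 1.9 \kappa - 1/8).
\end{align*}
For $k > 1/4$ this is integrable in~\eqref{inversion}, and the choice $\gamma = 1/|t|$ shows that $\mu_k < \infty$. Since $1.9 \kappa - 1/8 \geq \kappa + 1/10$, iteration proves that \emph{all $\mu_k$ are finite}, and that $v$ and $\nabla v$ have every order.

\subsection*{Step 4: Gaussian decay}
We show that $a_k \leq C \sqrt{k}$. Let $|\lambda| = 1$ with $10^{-2} \leq |\arg \lambda| < \pi/2$, and put $\theta_0 := \delta_1 / 2$. By Step 3 and the two-constants theorem, Proposition~\ref{Prop: moments} applies. Each $m_k$ is bounded uniformly in $\lambda$ and in the rescaling.

We first explain how to return to $u$. Let $k \geq 2$, and suppose that $m_k \leq Q \tilde{\gamma}^{-k/2}$ for all these $\lambda$ and all rescalings. Then
\begin{align}
\label{transfer}
\| \nabla v(\lambda) \|_k + |\lambda|^{1/2} \| v(\lambda) \|_k \leq C Q |\lambda|^{-3/4} \max(0.98 \, \gamma, c |\tau|)^{-k/2} \qquad (\gamma > 0).
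\end{align}
Outside the sector $|\arg \lambda| < 10^{-2}$ this is scaling. Inside, apply the Phragm\'en--Lindel\"of principle to $\lambda^{k/2 + 3/4} (\nabla v, \lambda^{1/2} v)$, which is bounded by Step 3. Now use~\eqref{inversion} with $\gamma = k / (2|t|)$ and Sobolev's inequality. This gives
\begin{align}
\label{return}
\mu_k + \sup_{t<0} |t|^{1/4} \| Y^k \nabla u(t) \|_{\L^2} \leq C k^3 Q \Big( \frac{e}{0.49 \, k} \Big)^{k/2}.
\end{align}

\emph{A crude bound.} Proposition~\ref{Prop: moments}(1), \eqref{F}, and~\eqref{return} give $a_k \leq C a_{k/1.9} + k^C$ for good $k$. By H\"older's inequality, $a_l \leq C a_k$ for $1 \leq l \leq k$. Hence $a_k$ grows at most polynomially. Using Proposition~\ref{Prop: moments}(1) again and interpolating between good exponents, we find $\alpha$ such that
\begin{align*}
a_k \leq C k^\alpha \quad (k \geq 1) \qquad \text{and} \qquad m_k \leq k^{\alpha k} \quad (k \geq 2).
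\end{align*}

\emph{The sharp bound.} For $N \geq 1$ put $w(k) := \sqrt{k} (1 + k/N)^\alpha$ and $\Lambda := \sup_{k \geq 1} a_k / w(k)$. The crude bound shows that $\Lambda < \infty$. We have $1.02 / \sqrt{1.9} < 3/4$ and $\Gamma(k/2 + 3/4) \leq C k (k / 2e)^{k/2}$. So~\eqref{F} yields $f_k \leq C W(k)$ for $k \geq 2$, where
\begin{align*}
W(k) = (b k (1 + k/N)^\alpha)^k, \qquad b := \tfrac{3}{4} \Lambda (2 e \tilde{\gamma})^{-1/2}.
\end{align*}
Suppose that $\Lambda$ is so large that $b \geq b_0$. By the crude bound, $\sup_k m_k / W(k) < \infty$. Proposition~\ref{Prop: moments}(2) gives $m_k \leq C W(k)$, and~\eqref{return} turns this into
\begin{align}
\label{improved}
\mu_k \leq C k^3 \Big( \frac{3}{4 \sqrt{0.98}} \Lambda w(k) \Big)^k \leq C k^3 (0.76 \, \Lambda w(k))^k.
\end{align}
Here $C$ is independent of $N$ and $\Lambda$. Thus $a_k \leq 0.8 \, \Lambda w(k)$ for $k \geq k_1$, with $k_1$ independent of $N$ and $\Lambda$. The supremum defining $\Lambda$ is then determined by $k \leq k_1$. In either case $\Lambda \leq C$ uniformly in $N$, and letting $N \to \infty$ gives $a_k \leq C \sqrt{k}$.

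Repeating the argument with this bound, \eqref{return} also gives the corresponding moments of $\nabla u$. Summing the exponential series, we see that $u$ and $\nabla u$ decay like $e^{-cY^2}$. Define
\begin{align*}
U(\zeta, t) := |t|^{1/2} u(\zeta |t|^{1/2} \, \cdot, t) \big|_{K_{1,2}} \in \H^1(K_{1,2}).
\end{align*}
By Lemma~\ref{Lem: analytic} and the two-constants theorem in the time variable, there are small $c_0, \vartheta > 0$ such that
\begin{align}
\label{Gauss}
\| U(\zeta, t) \|_{\H^1} \leq C e^{-c_0 \zeta^2} \qquad (\zeta \geq 1, \ |\arg(-t)| \leq 2 \vartheta).
\end{align}

\subsection*{Step 5: Opening the sector of analyticity}
The next lemma converts Gaussian smallness into analyticity in a sector. Its angle is proportional to the \emph{square root} of the Gaussian rate.

\begin{lemm}
\label{Lem: continuation}
Let $|\omega| = |\omega'| = 1$ and $|\arg \omega| \leq \pi/2 - \eps$. There is $c_1 = c_1(K, \eps) > 0$ such that the following holds for each $a \in (0,1)$ and all sufficiently small $\sigma > 0$, depending on $a$, $K$, and $\eps$. Let $w$ be a solenoidal solution to
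\begin{align*}
\pd_s w - \omega \Delta w + \omega' (w \cdot \nabla) w + \nabla q = 0 \quad \text{in } K_{1/8, 16} \times (-\sigma, 0]
\end{align*}
that vanishes on $\pd K$ and has zero flux through spheres. If $\sum_{l \leq 2} \| \pd_s^l w(s) \|_{\H^1} \leq e^{-a/\sigma}$ for all $s$, then $\beta \mapsto w(e^\beta \cdot, 0) \in \H^1(K_{1,2})$ extends holomorphically to $|\beta| < c_1 \sqrt{a}$, with norm at most one.
\end{lemm}

\begin{proof}
Cut off $w$ near $s = -\sigma$ and near the two spherical ends, and restore the divergence with Bogovski\u{\i}'s operator. We obtain a solution $z$ of the same equation on $G := K_{1/8, 16}$, with values in $V(G)$ and with a force $f$. Both vanish for $s \leq -\sigma$. On a neighborhood of $\overline{K_{1/2,4}} \times [-\sigma/2, 0]$ we have $z = w$ and $f = 0$. By the Ne\v{c}as inequality, $f$ and $\pd_s f$ are bounded in $V(G)'$ by $C \sigma^{-C} e^{-a/\sigma}$.

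Let $\chi(r,s)$ be a cut-off with support in $(1/2, 4) \times (-\sigma/2, 0]$ that equals one on $[1,2] \times \{ 0 \}$ and varies on the time scale $\sigma$. For small real $\beta$, pull back the unknown and the test fields by the Piola transform of $x \mapsto e^{\beta \chi(r,s)} x$. This preserves $V(G)$ and leaves $f$ unchanged. The transformed weak equation is
\begin{align}
\label{deformed}
(\pd_s + \omega A) z^\beta + \mathsf{L}_\beta z^\beta + \mathsf{B}_\beta(z^\beta, z^\beta) = f,
\end{align}
with smooth coefficients that are holomorphic in $\beta$. The operator $\mathsf{L}_\beta$ consists of perturbations of size $O(\beta)$ of the mass form and of the $\H^1$-form, and of terms $O(\beta / \sigma) (\nabla z^\beta, z^\beta)$ tested in $\L^2$. The term $\mathsf{B}_\beta$ is the transformed convection.

Put $\Lambda := a / (2 \sigma^2) \geq 1 / \sigma$ and $\mu := \Lambda + |\tau|$. Let $\tilde{z}(\tau)$ be the Fourier transform in time of $e^{-\Lambda s} z$, and define
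\begin{align*}
\| z \|_{\mathcal{E}}^2 := \int \mu^2 \| (\mu + A)^{1/2} \tilde{z} \|_{\L^2}^2 \, d\tau, \qquad \| f \|_{\mathcal{F}}^2 := \int \mu^2 \| (\mu + A)^{-1/2} \tilde{f} \|_{\L^2}^2 \, d\tau.
\end{align*}
We use the corresponding spaces of restrictions to $s \leq 0$. Since $|\Lambda + i \tau + \omega x| \geq c (\mu + x)$ for $x \geq 0$, the causal operator $(\pd_s + \omega A)^{-1}$ is bounded from $\mathcal{F}$ to $\mathcal{E}$. Moreover,
\begin{align*}
\| \mathsf{L}_\beta \|_{\mathcal{E} \to \mathcal{F}} \leq C |\beta| (1 + \sigma^{-1} \Lambda^{-1/2}) \leq C |\beta| / \sqrt{a}.
\end{align*}
The space $\mathcal{E}$ controls the norm of $e^{-\Lambda s} z$ in $\H^1_s(V(G))$, and $e^{\Lambda s} \leq 1$ for $s \leq 0$. Hence $\mathsf{B}_\beta : \mathcal{E} \times \mathcal{E} \to \mathcal{F}$ is uniformly bounded. Finally,
\begin{align*}
\| f \|_{\mathcal{F}} \leq C \sigma^{-C} e^{\Lambda \sigma - a/\sigma} = C \sigma^{-C} e^{-a/(2\sigma)}.
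\end{align*}
For $|\beta| < c_1 \sqrt{a}$ and small $\sigma$, the contraction principle gives a small solution $z^\beta \in \mathcal{E}$ to~\eqref{deformed} that is holomorphic in $\beta$ and vanishes for $s \leq -\sigma$. For real $\beta$, its push-forward solves the same problem as $z$ and lies in $\L^\infty_s(V(G))$. By the energy method it equals $z$. Thus $z^\beta(x,0) = e^{2 \beta} w(e^\beta x, 0)$ on $K_{1,2}$, which proves the lemma.
\end{proof}

Put $\mathcal{S}_j := \{ t : -2^{-j} \vartheta < \arg(-t) < \vartheta + 2^{-j} \vartheta \}$. Call $\Theta > 0$ \emph{admissible} if there are $j$ and $Y_1$ such that $u(\zeta \, \cdot, t)|_{K_{1,2}}$ extends holomorphically in $(\zeta, t)$, with $\| U(\zeta,t) \|_{\H^1} \leq C$ for
\begin{align*}
0 \leq \arg \zeta \leq \Theta, \qquad |\zeta| \geq Y_1, \qquad t \in \mathcal{S}_j.
\end{align*}
The equation, the boundary condition, and the vanishing of the flux persist under continuation. By Lemma~\ref{Lem: analytic}, some $\Theta_0 > 0$ is admissible.

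Let $\Theta \in [\Theta_0, \pi/4 + \vartheta/4]$ be admissible. Apply the Phragm\'en--Lindel\"of principle to $\exp(i c_0 e^{-2 i \Theta} \zeta^2) U(\zeta,t)$. This function is bounded on $\arg \zeta = \Theta$, and by~\eqref{Gauss} also on $\arg \zeta = 0$. For $0 < \delta < \Theta_0$ and $\theta := \Theta - \delta$ we obtain
\begin{align}
\label{edge}
\| U(\zeta,t) \|_{\H^1} \leq C \exp(- c_0 \sin(2 \delta) |\zeta|^2) \qquad (\arg \zeta = \theta, \ |\zeta| \geq Y_1, \ t \in \mathcal{S}_j).
\end{align}
Let $t_0 \in \mathcal{S}_{j+1}$. By scaling we may assume $|t_0| = 1$. For large $\rho$ put
\begin{align*}
w(x,s) := \rho \, u(e^{i \theta} \rho x, \, t_0 + e^{i \vartheta} \rho^2 s), \qquad -\sigma < s \leq 0, \quad \sigma := \rho^{-2}.
\end{align*}
The times involved stay in $\mathcal{S}_{j+1}$. The field $w$ solves the equation of Lemma~\ref{Lem: continuation} with $\omega = e^{i (\vartheta - 2 \theta)}$, and $|\vartheta - 2 \theta| \leq \pi/2 - \vartheta/2$. By~\eqref{edge} and Cauchy's estimates in time, the smallness hypothesis holds for large $\rho$ with $a = c_2 \delta$. Here $c_2 > 0$ depends only on $c_0$.

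Fix $\delta$ so small that $c_1 \sqrt{c_2 \delta} \geq 3 \delta$. This choice is independent of $\Theta$, $j$, and $Y_1$. The lemma continues $U(\cdot, t_0)$ boundedly up to the angle $\Theta + \delta$. The continuation is holomorphic in $t_0$, since its Taylor coefficients on the ray $\arg \zeta = \theta$ are. So $\Theta + \delta$ is admissible.

After finitely many steps we reach an admissible $\Theta > \pi/4$. Let $t < 0$ be real. As $u$ is real-valued, $U(\cdot, t)$ is bounded and holomorphic for $|\arg \zeta| \leq \Theta$ and $|\zeta| \geq Y_1$. Map a translate of this sector onto a half-plane. By~\eqref{Gauss} we get a bounded holomorphic function that decays like $\exp(-c x^{4 \Theta / \pi})$ along the real axis. Since $4 \Theta / \pi > 1$, it vanishes. Hence $u(t) = 0$ for large $r$, and then everywhere by Lemma~\ref{Lem: analytic}. This proves Theorem~\ref{Thm: BU}. \qed

\section{Proofs of the main results}
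\label{Sec: main}
\noindent
An \emph{ancient solution} is a solution on $(-\infty, 0]$, on some tangent domain of $\Omega$, that is bounded in $\L^3 \cap \L^4$. Put $M(u) := \limsup_{t \to -\infty} \| u(t) \|_{\L^3}$. By Lemma~\ref{Lem: smoothing}, every nonzero ancient solution satisfies
\begin{align}
\label{mass}
\liminf_{t \to -\infty} \| u(t) \|_{\L^3} \geq \eps_0.
\end{align}

\subsection*{Proof of Theorem~\ref{Thm: main}}
Suppose that $T_* < \infty$ and that the solution is bounded in $\L^3$. Choose times $t_j \nearrow T_*$ at which its $\L^4$-norm $N_j$ is maximal on $[T_*/2, t_j]$, so that $N_j \to \infty$. Rescale by $N_j^{-4}$, and center at the balls provided by Lemma~\ref{Lem: compact}(2). The limit is a nonzero ancient solution.

Let $M_*$ be the infimum of $M(u)$ over all nonzero ancient solutions. Pick one, $u$, on a tangent domain $G$, with
\begin{align}
\label{minimal}
M(u)^3 < M_*^3 + \eps_0^3.
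\end{align}
After a shift in time, $u(0) \neq 0$. We have $G \neq \BR^3$. Indeed, in the whole space $u$ would be a bounded mild ancient solution that is bounded in $\L^3$, and such solutions vanish~\cite[Thm.~1.2]{AB1}.

\emph{The solution $u$ is of type I.} Split $u(t)$ at the height $L |t|^{-1/2}$. For large $L$, the upper part has $\L^2$-norm at most $\eps_0 |t|^{1/4}$. Since $u(0) \neq 0$, Lemma~\ref{Lem: smoothing} shows that
\begin{align}
\label{low part}
\big\| u(t) 1_{|u(t)| \leq L |t|^{-1/2}} \big\|_{\L^3} \geq \eps_0 \qquad \text{for large } |t|.
\end{align}
Suppose that $|t_j|^{1/8} \| u(t_j) \|_{\L^4} \to \infty$. Then $t_j \to -\infty$. Pick $s_j \leq t_j$ with
\begin{align*}
N_j := \| u(s_j) \|_{\L^4} \geq \tfrac12 \sup_{s \leq t_j} \| u(s) \|_{\L^4}.
\end{align*}
Rescale at time $s_j$ by $N_j^{-4} = o(|s_j|^{1/2})$. After centering, Lemma~\ref{Lem: compact} yields a nonzero ancient solution $\tilde{u}$. The part of $u$ in~\eqref{low part} tends to zero uniformly under this rescaling. So Fatou's lemma gives $M(\tilde{u})^3 \leq M(u)^3 - \eps_0^3 < M_*^3$, a contradiction. Thus
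\begin{align}
\label{type I again}
\| u(t) \|_{\L^4} \leq C |t|^{-1/8} \qquad (t < 0).
\end{align}

\emph{The solution $u$ is localized.} Call $(x,t)$ a \emph{$c$-point} if $|t|^{1/8} \| u(t) \|_{\L^4(B(x, |t|^{1/2}))} \geq c$. There are $L > 1$ and $\eps > 0$ such that, for large $|t|$, the quantity $|s|^{1/8} \| u(s) \|_{\L^4}$ exceeds $\eps$ somewhere in $[Lt, t]$. Otherwise~\eqref{mild}, started at $Lt$, and a continuity argument would give $\| u(0) \|_{\L^4} \leq C |t|^{-1/8}$. By Lemma~\ref{Lem: compact}(2) there is $c_* > 0$ such that for large $n$ we find a $c_*$-point $(x_n, t_n)$ with $-L^{n+1} \leq t_n \leq -L^n$.

Fix $c > 0$. Any two $c$-points $(x,t)$ and $(x',t')$ with $L^2 t \leq t' \leq t$ and $|t|$ large satisfy $|x - x'| \leq C_c |t|^{1/2}$. If not, rescale by $|t|^{1/2}$ along a sequence of such pairs. Centering at $x$ and at $x'$ gives, by~\eqref{type I again}, two nonzero solutions $u^1$ and $u^2$ on $(-\infty, -1]$ with
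\begin{align*}
\| u^1(s) \|_{\L^3}^3 + \| u^2(s) \|_{\L^3}^3 \leq M(u)^3 \qquad (s \leq -1).
\end{align*}
By~\eqref{mass}, $M(u^1)^3 \leq M(u)^3 - \eps_0^3$, contrary to~\eqref{minimal}.

Summing a geometric series gives $|x_n| \leq C L^{n/2}$. Consequently every $c$-point with large $|t|$ has $|x| \leq C_c |t|^{1/2}$. By Lemma~\ref{Lem: compact}(2),
\begin{align}
\label{tight}
\lim_{R \to \infty} \limsup_{t \to -\infty} |t|^{1/8} \| u(t) \|_{\L^4(|x| > R |t|^{1/2})} = 0.
\end{align}

\emph{Passage to a cone.} Since $\Omega$ is tame, there are $\rho_j \to \infty$ such that $\rho_j^{-1} G$ converges to a Lipschitz cone $K$. Apply Lemma~\ref{Lem: compact} on the intervals $(-\infty, -1/n]$. A subsequence of $u_j := \rho_j u(\rho_j x, \rho_j^2 t)$ converges to a solution $u_\infty$ on $K \times (-\infty, 0)$. It is nonzero because of the points $(x_n, t_n)$, and it satisfies~\eqref{type I} by~\eqref{type I again} and~\eqref{tight}. Letting $s \to -\infty$ in~\eqref{mild} gives~\eqref{ancient}.

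Since $u(0) \in \L^3$, we have $u_j(0) \rightharpoonup 0$ in $\L^3$. By Proposition~\ref{Prop: Lp},
\begin{align*}
\Big\| u_j(0) + \int_{-L}^0 S_j(-s) (u_j \otimes u_j)(s) \, ds \Big\|_{\L^4} \leq C L^{-1/8} \qquad (L > 0).
\end{align*}
Test with $\phi \in \C_c^\infty(\BR^3)$. The integrand is then dominated by $C |s|^{-3/4}$, so~\eqref{Mosco} allows us to let $j \to \infty$. Letting $L \to \infty$ afterwards shows that the integral in~\eqref{ancient} for $u_\infty$ vanishes at $t = 0$. Theorem~\ref{Thm: BU} gives $u_\infty = 0$, a contradiction. \qed

\subsection*{Proof of Corollary~\ref{Cor: Leray}}
By weak continuity, $u(0) \in \L^2_\sigma \cap \L^3_\sigma$. Let $\tilde{u}$ be the maximal mild solution with this datum, and let $T' < T_*$. As $\tilde{u} \otimes \tilde{u} \in \L^2((0,T') \times \Omega)$, it lies in the energy class and satisfies the energy equality. Being continuous with values in $\L^3$, it is on $[0,T']$ the sum of a bounded field and a field that is small in $\L^\infty(0,T'; \L^3)$. The usual relative energy estimate then shows that it agrees with every Leray--Hopf solution with the same datum, see~\cite{SvW}. If $T_* \leq T$, then $\tilde{u} = u$ would be bounded in $\L^3$ on $[0,T_*)$, contradicting Theorem~\ref{Thm: main}. Hence $T_* > T$. \qed

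\end{document}
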